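# The optimal Berry–Esseen inequality for sub-Gaussian vectors and validity of the bootstrap in dimension $p=o(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a standardized sum of $n$ independent sub-Gaussian random vectors in $\mathbb R^p$ is within $C\sqrt{p/n}$ of the normal law, uniformly over all convex sets. The constant depends only on the sub-Gaussian parameter. The summands may be discrete and skewed, and their coordinates may be dependent. The order is optimal for all $p$ and $n$. The best previous bound was $p/\sqrt n$, so the admissible dimension increases from $o(\sqrt n)$ to $o(n)$. As a consequence, Efron's bootstrap and the weighted bootstrap are consistent for every norm, and every other quasi-convex function, of the sum whenever $p=o(n)$. The proof rests on a bound for the Fisher information of a slightly smoothed sum and on a sharp bound for the third moment tensor of a sub-Gaussian vector.

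## 1. Introduction

Let $X_1,\dots,X_n\in\mathbb R^p$ be independent centered random vectors, and suppose that
$$S_n:=n^{-1/2}\sum\nolimits_{i=1}^nX_i$$
has covariance matrix $I_p$. We ask how large $p$ can be if normal and bootstrap approximations of $\mathbf P(S_n\in A)$ are to be valid for an arbitrary convex set $A$. This covers confidence regions for a mean in any norm. We work under the usual tail assumption of high-dimensional statistics: a vector $X$ is *$\sigma$-sub-Gaussian* if
$$\mathbf E\exp(\alpha^\top X)\le\exp(\sigma^2\|\alpha\|^2/2)\qquad\forall\alpha\in\mathbb R^p.\tag{1.1}$$

Let $\mathscr C$ be the class of convex Borel sets, and let $Z\sim\mathcal N(0,I_p)$. Our main result is that, for $\sigma$-sub-Gaussian summands,
$$\sup_{A\in\mathscr C}|\mathbf P(S_n\in A)-\mathbf P(Z\in A)|\le C_\sigma\sqrt{p/n}.\tag{1.2}$$
We give a matching lower bound. We also show that (1.2) fails for sub-exponential vectors.

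Our starting point is the work of Zhilova (2020). For Euclidean balls she obtained an error of order $\{p^{K/(K-2)}/n\}^{1/2}$ by using a non-Gaussian approximation with $K-1$ matching moments, and she applied it to the bootstrap under condition (1.1). Her constants depend on $K$ and on the size of a Gaussian component of the approximating law. The rate $\sqrt{p/n}$ is the formal limit of these bounds as $K\to\infty$. By (1.2), the ordinary normal approximation already attains this limit, and it does so on all convex sets.

Let $S_n^*$ be the Efron or the weighted bootstrap version of $S_n$, and let $\mathbf P^*$ denote probability given the data. For every function $\psi$ with convex sublevel sets, we deduce from (1.2) that
$$\mathbf E\sup_t\bigl|\mathbf P^*(\psi(S_n^*)\le t)-\mathbf P(\psi(S_n)\le t)\bigr|\le C\,(p/n)^{1/6},\tag{1.3}$$
where $C$ depends only on $\sigma$ and on the fourth moment of the weights. The condition $p=o(n)$ is sharp. The exponent $1/6$ is not claimed to be.

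Let us describe the difficulty in proving (1.2). Adding $\mathcal N(0,uI_p)$ noise to $\sum X_i$ produces a smoothing error of order $p^{1/4}\sqrt{u/n}$ on convex sets. We can therefore afford only $u\lesssim\sqrt p$, whereas a single summand has squared length of order $p$. The proof has three ingredients.

1. Noise of variance about $p^{2/5}$, together with stronger noise in about $p^{1/5}$ directions, makes the Fisher information matrix of the sum as small in Frobenius norm as that of a normal vector (Lemma 3.2). This holds even for lattice distributions.
2. A sub-Gaussian vector satisfies $\|\mathbf EX^{\otimes3}\|_F\le C\sigma^3\sqrt p$ (Lemma 3.3). A direct moment estimate gives only $p^{3/4}$.
3. For convex sets, isotropic noise can be removed at a cost determined by its size in one direction rather than by its Euclidean length (Lemma A.2).

We now review earlier results on the bootstrap. Mammen (1993) studied linear models of growing dimension, and Chernozhukov, Chetverikov and Kato (2017) treated hyperrectangles and sparsely convex sets. For the Euclidean norm of a sub-Gaussian sum, Zhilova (2020) showed that $p=o(n)$ is necessary for Efron's bootstrap, and Fang and Koike (2024) showed that it is sufficient. Their argument is specific to centered balls.

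For normal approximation on $\mathscr C$, the bounds of Bentkus (2003, 2005) and Raič (2019) have order $p^{7/4}/\sqrt n$ in our setting. Fang and Koike (2024) obtained $p^{5/4}/\sqrt n$ up to a logarithm, which Cai, Yang and Zhang (2026) removed. Ling (2026) eliminated the factor $p^{1/4}$ from Bentkus's third-moment inequality. Zhilova (2026) proved a dimension-free fourth-moment inequality, which gives $p/\sqrt n$. She showed that this order is optimal under moment conditions on $\|X_i\|$ or on the coordinates, and that it improves to $\sqrt{p/n}$ when the coordinates are independent. In the Wasserstein distance, Courtade, Fathi and Pananjady (2019) obtained the rate $\sqrt{p/n}$ under a Poincaré inequality, which excludes discrete laws.

Several parts of our argument are borrowed. The induction on $n$ follows the scheme used by Bentkus (2003). Direction-dependent smoothing appears in Ling (2026) and Zhilova (2026), and Ling also distributes derivatives over independent blocks of summands. We use the projection property of scores (Stam, 1959), Gaussian integration by parts as in Nourdin and Peccati (2009), and mutual information bounds as in Russo and Zou (2016). Studying a conditional law through two resamples goes back to Hoeffding (1952). To our knowledge, the three ingredients listed above are new.

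### Structure of the paper

Section 2 states the Berry–Esseen inequality and the lower bounds. Section 3 proves the required properties of sub-Gaussian vectors. Section 4 is devoted to the bootstrap. The proofs for Sections 2 and 4 are in Appendices A and B.

### Notation

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm of a matrix or tensor, and $\preceq$ for the positive semidefinite order. The vector $Z$ is standard normal and independent of everything else. We put $\gamma_\Theta=\mathcal N(0,\Theta)$ and $\gamma_t=\mathcal N(0,tI)$.

For a finite signed measure, $\|\mu\|_1$ is the total variation norm and $\|\mu\|_{\mathscr C}=\sup_{A\in\mathscr C}|\mu(A)|$. By inner regularity, compact convex sets suffice in this supremum. Note that $\|\mu*\nu\|_{\mathscr C}\le\|\mu\|_{\mathscr C}\|\nu\|_1$.

The letters $c,C$ denote positive absolute constants. For $\sigma\ge1$, $C_\sigma$ denotes a quantity of the form $C\sigma^{C}$. All of these may change from line to line.

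## 2. Berry–Esseen inequality over convex sets

**Theorem 2.1.** *There are absolute constants $C,a>0$ with the following property. Let $X_1,\dots,X_n\in\mathbb R^p$ be independent, let $X_i$ be $\sigma_i$-sub-Gaussian, and suppose that*
$$n^{-1}\sum\nolimits_i\operatorname{Var}X_i=I_p,\qquad n^{-1}\sum\nolimits_i\sigma_i^4\le\sigma^4.$$
*Then*
$$\sup_{A\in\mathscr C}|\mathbf P(S_n\in A)-\mathbf P(Z\in A)|\le C\sigma^a\sqrt{p/n}.$$

*Remark 2.1 (General covariance).* The class $\mathscr C$ is affine invariant. If $\Sigma=\operatorname{Var}S_n$ is invertible, one applies the theorem to $\Sigma^{-1/2}X_i$. The individual matrices $\operatorname{Var}X_i$ may be singular. We have not optimized the exponent $a$.

*Remark 2.2 (Matching moments).* Any two sums satisfying the hypotheses are within $2C\sigma^a\sqrt{p/n}$ of each other on $\mathscr C$. Thus no moments beyond the second need to be matched in order to reach the range $p=o(n)$.

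**Lemma 2.1 (Optimality of the rate).** *For all $p,n\ge1$ there are i.i.d. $\sqrt2$-sub-Gaussian vectors with covariance $I_p$ such that*
$$\sup_{A\in\mathscr C}|\mathbf P(S_n\in A)-\mathbf P(Z\in A)|\ge c\min\{1,\sqrt{p/n}\}.$$

**Lemma 2.2 (Sub-exponential tails do not suffice).** *Let $g\sim\mathcal N(0,I_q)$ and $p=q(q-1)/2$, and let the $X_i$ be i.i.d. copies of $X=(g_jg_k)_{j<k}$. Then $\operatorname{Var}X=I_p$, and $\mathbf E\exp(c|v^\top X|)\le2$ for all unit vectors $v$. However, if $q\to\infty$ and $q\le n=o(p^{3/2})$, then*
$$\sup_{A\in\mathscr C}|\mathbf P(S_n\in A)-\mathbf P(Z\in A)|\to1.$$

## 3. Properties of sub-Gaussian vectors and their smoothed sums

We first collect some standard facts. Let $X,X'$ be independent and $1$-sub-Gaussian. Then $\mathbf EX=0$ and $\operatorname{Var}X\preceq I$. For symmetric matrices $W$,
$$\begin{aligned}\log\mathbf Ee^{X^\top WX/2}&\le\operatorname{tr}W&&\text{if }0\preceq W\preceq I/2,\\ \log\mathbf Ee^{X^\top WX'}&\le\|W\|_F^2&&\text{if }\|W\|\le1/2.\end{aligned}\tag{3.1}$$
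The first bound follows from $\mathbf Ee^{X^\top WX/2}=\mathbf Ee^{X^\top W^{1/2}Z}\le\det(I-W)^{-1/2}$. The second follows from the first by conditioning on $X$. For $W\succeq0$ and $j\ge2$, the second bound and Minkowski's inequality give, respectively,
$$\mathbf E|X^\top WX'|^j\le3\,j!\,(2\|W\|_F)^j,\qquad\mathbf E(X^\top WX)^{j/2}\le(Cj\operatorname{tr}W)^{j/2}.\tag{3.2}$$

Let $\mathcal I(X;Y)$ denote mutual information, and let $\mu$ be the law of $X$. The Donsker–Varadhan inequality, applied conditionally on $Y$, gives
$$\mathbf Eh(X,Y)\le\mathcal I(X;Y)+\mathbf E\log\int e^{h(x,Y)}\mu(dx).\tag{3.3}$$
We also use the bound $\mathcal I(X;X+\sqrt sZ)\le\mathbf E\|X\|^2/(2s)$.

Suppose that $Y$ has an independent nondegenerate Gaussian summand, and let $f$ be its density. Its score $\rho_Y=-\nabla\log f(Y)$ satisfies $\mathbf E[\rho_YF(Y)]=\mathbf E\nabla F(Y)$ for $F\in C_c^\infty$. Its Fisher information matrix is $J(Y)=\mathbf E\rho_Y\rho_Y^\top$. If $B$ is independent of $Y$, then
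$$\rho_{Y+B}=\mathbf E[\rho_Y\mid Y+B],\qquad J(Y+B)\preceq J(Y).\tag{3.4}$$

**Lemma 3.1 (Posterior means).** *Let $X$ be $\sigma$-sub-Gaussian, and let $B\sim\mathcal N(0,\Lambda^{-1})$ be independent of $X$. Then $Q=\operatorname{Var}(\mathbf E[X\mid X+B])$ satisfies $\|Q\|_F\le4\sigma^4\|\Lambda\|_F$.*

*Proof.* By scaling, let $\sigma=1$. Put $Y=X+B$, and let $\tilde X$ be a conditionally independent copy of $X$ given $Y$. Then $\mathbf EX\tilde X^\top=Q\preceq I$. Set
$$L_x(y)=\exp(x^\top\Lambda y-x^\top\Lambda x/2),\qquad L(y)=\int L_x(y)\mu(dx).$$
With respect to $\mu\otimes\mu\otimes\gamma_{\Lambda^{-1}}$, the triple $(X,\tilde X,Y)$ has density $L_xL_{x'}/L$. Compare it with the probability measure of density $L_{x+x'}=L_xL_{x'}e^{-x^\top\Lambda x'}$, whose $(x,x')$-marginal is $\mu\otimes\mu$. Relative entropy decreases on passing to marginals, and $\mathbf E\log L(Y)\ge0$. Hence
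$$\mathcal I(X;\tilde X)\le\mathbf EX^\top\Lambda\tilde X-\mathbf E\log L(Y)\le\operatorname{tr}(\Lambda Q).$$
By (3.3), Jensen's inequality and (3.1),
$$\tfrac12\|Q\|_F^2=\mathbf EX^\top(Q/2)\tilde X\le\operatorname{tr}(\Lambda Q)+\tfrac14\|Q\|_F^2.$$
The Cauchy–Schwarz inequality completes the proof. $\square$

**Lemma 3.2 (Fisher information of a smoothed sum).** *Let $m\ge2$ and $s,\sigma\ge1$. Let $X_1,\dots,X_m\in\mathbb R^p$ be independent and $\sigma$-sub-Gaussian, with $\sum_i\operatorname{Var}X_i\succeq mI/2$. There is a matrix $\Theta\succeq0$ with*
$$\operatorname{rank}\Theta\le C_\sigma p/s^2,\qquad\|\Theta\|\le C_\sigma m/s,$$
*such that, for all $u\ge C_\sigma s\log m$,*
$$\Bigl\|J\Bigl(\sum\nolimits_iX_i+(\Theta+uI)^{1/2}Z\Bigr)\Bigr\|_F\le C_\sigma\frac{\sqrt p}{m}.$$

*Proof.* The average covariance matrix lies between $I/2$ and $\sigma^2I$. By a linear change of variables and (3.4), we may assume that it equals $I$.

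*Step 1: choice of the noise.* For $\Lambda\succ0$, let $B\sim\mathcal N(0,\Lambda^{-1})$ be independent of the $X_i$, and put
$$\hat X_i=\mathbf E[X_i\mid X_i+B],\qquad Q(\Lambda)=m^{-1}\sum\nolimits_i\operatorname{Var}\hat X_i\preceq I.$$
The map $Q(\cdot)$ is continuous, by Bayes' formula and because the $\hat X_i$ are bounded in $L^4$. Let $\beta=1/(8\sigma^4)$. Brouwer's theorem on the set $\{s^{-1}I\preceq\Lambda\preceq(s^{-1}+\beta)I\}$ gives a solution of
$$\Lambda=s^{-1}I+\beta Q,\qquad Q=Q(\Lambda).\tag{3.5}$$
Fix this $\Lambda$. It commutes with $Q$, and $I\preceq s\Lambda$ and $\beta Q\preceq\Lambda$. Lemma 3.1 gives $\beta\|Q\|_F\le\|\Lambda\|_F/2$, so
$$\|\Lambda\|_F\le2\sqrt p/s,\qquad\|Q\|_F\le8\sigma^4\sqrt p/s.\tag{3.6}$$
Let $\Pi$ be the spectral projector of $Q$ for the eigenvalues greater than $1/4$, and put $\Theta=(m/s)\Pi$. Since $\operatorname{rank}\Pi\le16\|Q\|_F^2$, this matrix has the stated rank and norm.

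*Step 2: an identity for the score.* Let $Y'=\sum_iX_i+B'$ and $Y=Y'+B$, where $B'$ is a further independent Gaussian vector with covariance at least $I+\Theta$. Write $\rho'$ and $\rho$ for their scores.

Put $e_i=\hat X_i-X_i$. The vector $Y$ is the sum of $X_i+B$ and a vector independent of $(X_i,B)$, so $\mathbf E[e_i\mid Y]=0$. Decompose
$$m^{-1}\sum\nolimits_ie_i=g+N,\qquad g=m^{-1}\sum\nolimits_i\mathbf E[e_i\mid B]=m^{-1}\sum\nolimits_i\mathbf E[\hat X_i\mid B].$$
Then
$$\mathbf ENN^\top\preceq I/m,\qquad\mathbf Egg^\top\preceq Q,\qquad\mathbf EgB^\top=I-Q.\tag{3.7}$$
The first relation holds because the $e_i$ are independent given $B$ and $\mathbf Ee_ie_i^\top\preceq\operatorname{Var}X_i$. The second is Jensen's inequality. For the third, $e_i$ is orthogonal to $X_i+B$, so $\mathbf Ee_iB^\top=-\mathbf Ee_iX_i^\top=\operatorname{Var}X_i-\operatorname{Var}\hat X_i$.

Write $B=\Lambda^{-1/2}Z$, and let $g=\sum_{k\ge1}g_k(Z)$ be the Hermite expansion of $g$. With $Dg_k$ denoting the Jacobian matrix, define in $L^2$
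$$\Gamma=\sum\nolimits_{k\ge1}k^{-1}Dg_k(Z)\Lambda^{-1/2}.$$
Orthogonality and (3.7) give
$$\mathbf E\Gamma=I-Q,\qquad\mathbf E\Gamma\Lambda\Gamma^\top=\sum\nolimits_kk^{-1}\mathbf Eg_kg_k^\top\preceq Q.\tag{3.8}$$
For $F\in C_c^\infty$, integrate by parts first in $B$ and then in $Y'$:
$$\mathbf E[gF(Y)]=\mathbf E[\Gamma\nabla F(Y)]=\mathbf E[\Gamma\rho'F(Y)].$$
Consequently $\mathbf E[\Gamma\rho'+N\mid Y]=\mathbf E[g+N\mid Y]=0$. Subtracting $\beta$ times this identity from $\rho=\mathbf E[\rho'\mid Y]$, we obtain
$$\rho=\mathbf E[M\rho'+\beta Q\Pi\rho'-\beta N\mid Y],\qquad M:=I-\beta\Gamma-\beta Q\Pi.\tag{3.9}$$

*Step 3: contraction.* The matrix $\mathbf EM=(1-\beta)I+\beta Q(I-\Pi)$ commutes with $\Lambda$, and its eigenvalues lie in $[0,1-3\beta/4]$. By (3.8) and (3.5),
$$\mathbf EM\Lambda M^\top\preceq(1-3\beta/4)^2\Lambda+\beta^2Q\preceq\{(1-3\beta/4)^2+\beta\}\Lambda\preceq(1-\beta/6)^2\Lambda.$$
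Suppose that $J(Y')\preceq b^2\Lambda$. As $M$ is independent of $\rho'$, the second moment matrix of $M\rho'$ is at most $b^2(1-\beta/6)^2\Lambda$.

Since $J(Y')\preceq(I+\Theta)^{-1}$, the second moment matrix of $\beta Q\Pi\rho'$ is at most $(s/m)\beta^2Q^2\preceq(s/m)\Lambda$. That of $\beta N$ is at most $I/m\preceq(s/m)\Lambda$. Applying the triangle inequality in $L^2$ to each linear functional of (3.9), we get
$$J(Y)\preceq\bigl\{(1-\beta/6)b+2\sqrt{s/m}\bigr\}^2\Lambda.$$

Start with $\operatorname{Var}B'=I+\Theta$, for which $b=\sqrt s$ is admissible. Repeat this step $k=\lceil3\beta^{-1}\log m\rceil$ times, with independent copies of $B$. The resulting Fisher information matrix is at most $(13/\beta)^2(s/m)\Lambda$. The total noise covariance is $I+\Theta+k\Lambda^{-1}\preceq\Theta+(1+ks)I$. Now (3.4) and (3.6) give the claim. $\square$

**Lemma 3.3 (Third moments).** *If $X\in\mathbb R^p$ is $\sigma$-sub-Gaussian and $W\succeq0$, then*
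$$\|\mathbf E(W^{1/2}X)^{\otimes3}\|_F^2\le C\sigma^6\|W\|\,\|W\|_F^2.$$
*In particular, $\|\mathbf EX^{\otimes3}\|_F\le C\sigma^3\sqrt p$.*

*Proof.* Let $\sigma=1$.

*Step 1: a bound for cubic forms.* Let $H(x)=\sum_jx_jH_j$, where the $H_j$ are symmetric matrices. Suppose that $R=\sum_jH_j^2\preceq I$, $\operatorname{tr}R\le D$ and $\mathbf E\|X\|^2\le D$. We claim that
$$\mathbf EX^\top H(X)X\le CD.\tag{3.10}$$

Put $\phi_t(x)=x^2/(x^2+t^2)=1-t\operatorname{Im}(x-\mathrm it)^{-1}$. For $t\ge1$, let $s=t^{4/3}$, $Y=X+\sqrt sZ$ and $G=\sqrt sH(Z)$. The resolvents $\mathcal R=(H(X)-\mathrm it)^{-1}$ and $\mathcal R'=(H(Y)-\mathrm it)^{-1}$ have norm at most $1/t$, and
$$\mathcal R'=\mathcal R-\mathcal RG\mathcal R+\mathcal RG\mathcal R'G\mathcal R.$$
We have $\mathbf E_ZG=0$ and $\mathbf E_ZG^2\preceq sI$. The latter implies $\|\mathbf E_ZG\mathcal R'G\|\le s/t$ by the Cauchy–Schwarz inequality. Therefore
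$$\|\mathbf E_Z\phi_t(H(Y))-\phi_t(H(X))\|\le s/t^2.\tag{3.11}$$

The resolvent identity also gives $\|\phi_t(H(Y))-\phi_t(G)\|_F\le\|H(X)\|_F/t$. Moreover, $\mathbf E\|H(X)\|_F^2\le\operatorname{tr}R\le D$, and Wick's formula gives $\mathbf E\operatorname{tr}G^4\le3s^2\operatorname{tr}R^2\le3s^2D$. Since $\phi_t(x)\le x^2/t^2$, it follows that
$$\mathbf E\|\phi_t(H(Y))\|_F^2\le2D/t^2+6s^2D/t^4.$$
By (3.3) and (3.1),
$$\mathbf E\|\phi_t(H(Y))X\|^2\le4\mathcal I(X;Y)+2\mathbf E\|\phi_t(H(Y))\|_F^2.$$
Combining these bounds with (3.11), we obtain
$$\mathbf E\|\phi_t(H(X))X\|^2\le CD(s^{-1}+t^{-2}+s^2t^{-4})\le CDt^{-4/3}.$$
For $t<1$ the left-hand side is at most $D$. Since $\int_0^\infty\phi_t(x)^2dt=\pi|x|/4$, integration over $t$ proves (3.10).

*Step 2: restriction to a subspace.* Let $F(D)$ be the supremum of $\|\mathbf EX^{\otimes3}\|_F^2$ over all $1$-sub-Gaussian vectors, in any dimension, with $\mathbf E\|X\|^2\le D$. For a subspace $V$ with orthogonal projector $P_V$, put $T_V=\mathbf E[X\otimes P_VX\otimes P_VX]$. We claim that
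$$\|T_V\|_F^2\le64F(\dim V).\tag{3.12}$$

Let $Y=P_V(X+Z)$ and $\hat X=\mathbf E[X\mid Y]$. Inequality (3.3) with $h(x,Y)=x^\top\hat X$ gives $\mathbf E\|\hat X\|^2\le2\mathcal I(X;Y)\le\dim V$. Hence $\xi=(\hat X,Y)/2$ satisfies $\mathbf E\|\xi\|^2\le\dim V$. By Jensen's inequality $\xi$ is $1$-sub-Gaussian, because $(X,Y)/2$ is. Finally,
$$T_V=\mathbf E[X\otimes Y\otimes Y]=\mathbf E[\hat X\otimes Y\otimes Y]$$
is a block of $8\mathbf E\xi^{\otimes3}$. This proves (3.12).

*Step 3: recursion.* Let $\mathbf E\|X\|^2\le D$, $T=\mathbf EX^{\otimes3}$ and $\tau=\|T\|_F>0$. Write $T_j=(T_{jkl})_{k,l}$, and put $\lambda=768\tau^2/D$. Let $V$ be spanned by the eigenvectors of $\sum_jT_j^2$ with eigenvalues greater than $\lambda$, and let $U=V^\perp$. The trace of $\sum_jT_j^2$ is $\tau^2$, so $\dim V\le D/768$.

Step 1 applies to $H_j=\lambda^{-1/2}P_UT_jP_U$ and gives
$$\|T_U\|_F^2=\sqrt\lambda\,\mathbf EX^\top H(X)X\le C\tau\sqrt D.$$
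In a basis adapted to $U\oplus V$, two of any three indices belong to the same subspace. Hence
$$\tau^2\le3\|T_U\|_F^2+3\|T_V\|_F^2\le C\tau\sqrt D+192F(\lfloor D/768\rfloor).$$
Thus $F(D)\le CD+384F(\lfloor D/768\rfloor)$. Since $F(0)=0$, induction gives $F(D)\le2CD$ for all integers $D$. By (3.12), $\|T_V\|_F^2\le C\dim V$ for every subspace $V$.

*Step 4: weights.* Work in an eigenbasis of $W$, with eigenvalues $w_1\ge\dots\ge w_p$. Put $b_k=\sum_{j\le k}\sum_lT_{jkl}^2$. Step 3 shows that $\sum_{k\le r}b_k\le Cr$ for every $r$. By symmetry and summation by parts,
$$\sum_{j,k,l}w_jw_kw_lT_{jkl}^2\le6\sum_{j\le k\le l}w_jw_kw_lT_{jkl}^2\le6w_1\sum_kw_k^2b_k\le Cw_1\sum_kw_k^2.\qquad\square$$

## 4. Validity and accuracy of the bootstrap

In this section $X_1,\dots,X_n$ are independent, $\Sigma=\operatorname{Var}S_n$ is invertible, and each $\Sigma^{-1/2}X_i$ is $\sigma$-sub-Gaussian. The summands need not be identically distributed. For a bootstrap version $S_n^*$ of $S_n$, define
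$$\Delta^*:=\sup_{A\in\mathscr C}\Bigl(\mathbf E\,\bigl|\mathbf P^*(S_n^*\in A)-\mathbf P(S_n\in A)\bigr|^2\Bigr)^{1/2}.$$

### 4.1. Efron's bootstrap

Following Efron (1979), draw $X_1^*,\dots,X_n^*$ uniformly with replacement from $X_1-\bar X,\dots,X_n-\bar X$, where $\bar X$ is the sample mean. Put $S_n^*=n^{-1/2}\sum_iX_i^*$.

**Theorem 4.1 (Efron's bootstrap on convex sets).** *It holds that $\Delta^*\le C_\sigma(p/n)^{1/4}$.*

### 4.2. Weighted bootstrap

Let $\varepsilon_1,\dots,\varepsilon_n$ be i.i.d. and independent of the data, with $\mathbf E\varepsilon_i=0$, $\mathbf E\varepsilon_i^2=1$ and $\mathbf E\varepsilon_i^4\le\kappa$. Put $S_n^*=n^{-1/2}\sum_i\varepsilon_iX_i$. No condition is imposed on $\mathbf E\varepsilon_i^3$.

**Theorem 4.2 (Weighted bootstrap on convex sets).** *It holds that $\Delta^*\le C_{\sigma,\kappa}(p/n)^{1/4}$, where the constant depends only on $\sigma$ and $\kappa$. For standard normal weights, $\Delta^*\le C_\sigma\sqrt{p/n}$.*

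**Corollary 4.1 (Quasi-convex statistics).** *Let $\psi:\mathbb R^p\to\mathbb R$ be a Borel function with convex sublevel sets. Then (1.3) holds for both procedures. Suppose also that $\psi(\Sigma^{1/2}Z)$ has a continuous distribution function, as is the case for any norm. Then the quantile $\hat q(\alpha)=\inf\{t:\mathbf P^*(\psi(S_n^*)>t)\le\alpha\}$ satisfies*
$$\sup_{0<\alpha<1}\bigl|\mathbf P(\psi(S_n)>\hat q(\alpha))-\alpha\bigr|\le C_{\sigma,\kappa}(p/n)^{1/6},$$
*with $\kappa=4$ for Efron's bootstrap. For standard normal weights, both bounds hold with exponent $1/3$.*

### 4.3. Remarks on the range of dimensions

*Remark 4.1 (Necessity of $p=o(n)$).* This condition is necessary already for normal data and the Euclidean norm. See Zhilova (2020, Lemma 4.1(a)) for Efron's bootstrap, and Fang and Koike (2024, Proposition 3.1) for weights with $\operatorname{Var}(\varepsilon_i^2)>0$. The stronger condition $p^2=o(n)$, stated for the weighted bootstrap in Zhilova (2020, Lemma 4.1(b)), is not needed. For the Euclidean norm this already follows from Fang and Koike (2024, Section 4.2).

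*Remark 4.2 (Sets chosen from the data).* The supremum in $\Delta^*$ cannot be moved inside the expectation. With standard normal data and weights, the bootstrap law is $\mathcal N(0,I+E)$. For $p\le n$, the matrix $E$ typically has $\|E\|_F\asymp p/\sqrt n$ and $\|E\|\asymp\sqrt{p/n}$. Under the true and the bootstrap laws, the convex function $x^\top(I+E/\|E\|)x$ has standard deviation $O(\sqrt p)$, while its two means differ by order $p^{3/2}/\sqrt n$. It therefore separates the laws when $p\gg\sqrt n$.

## Appendix A. Proofs for Section 2

### A.1. Smoothing and replacement lemmas

Write $A\ominus D=\{x:x+D\subset A\}$. Let $A$ be closed and convex, and let $D$ be a centered ball of radius $h$ in an $r$-dimensional subspace. If $\nu$ is Gaussian with covariance at least $nI$, then
$$\nu\bigl((A+D)\setminus(A\ominus D)\bigr)\le Cr^{1/4}h/\sqrt n.\tag{A.1}$$
For $r=p$ and $\nu=\gamma_n$, this is the Gaussian perimeter bound of Ball (1993); see Raič (2019, Proposition 1.1 and Theorem 1.2). The general case follows by conditioning on the excess Gaussian component and on the coordinates orthogonal to $D$.

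In the next two lemmas, $\mu$ is any probability measure, $\nu$ is Gaussian with covariance at least $nI$, and $\Delta=\|\mu-\nu\|_{\mathscr C}$. The first lemma is a standard smoothing inequality.

**Lemma A.1.** *If $\Theta\succeq0$ has rank $r$, then*
$$\Delta\le2\|(\mu-\nu)*\gamma_\Theta\|_{\mathscr C}+Cr^{1/4}\sqrt{\operatorname{tr}\Theta/n}.$$

*Proof.* Let $D$ be the centered ball of radius $2\sqrt{\operatorname{tr}\Theta}$ in the range of $\Theta$, so that $\gamma_\Theta(D)\ge3/4$. Let $\alpha$ be the bound (A.1) for $2D$. For $x\in D$ we have $A\subset A+D-x\subset A+2D$. If $(\mu-\nu)(A)\ge0$, it follows that
$$\{(\mu-\nu)*\gamma_\Theta\}(A+D)\ge\tfrac34(\mu-\nu)(A)-\alpha-\tfrac14\Delta.$$
If $(\mu-\nu)(A)<0$, argue in the same way with $A\ominus D$. Now take the supremum over $A$. $\square$

**Lemma A.2.** *Let $u>0$ and $\omega=u\|\partial_u(\mu*\gamma_u)\|_{\mathscr C}$. Then*
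$$\Delta\le2\|(\mu-\nu)*\gamma_u\|_{\mathscr C}+C\bigl(\omega+p^{1/4}\sqrt{u/n}\bigr)\log(2p).$$

*Proof.* By scaling, let $u=1$; here $n$ may be any positive real number. We may assume that $\alpha:=p^{1/4}/\sqrt n\le1$. Pinsker's inequality gives $\|\nu*\gamma_1-\nu\|_1\le C\sqrt p/n\le C\alpha$. Hence
$$\delta:=\|\mu*\gamma_1-\nu\|_{\mathscr C}\le\|(\mu-\nu)*\gamma_1\|_{\mathscr C}+C\alpha.$$

Let $\xi\sim\mu$ and $Y=\xi+Z$. Fix a nonempty compact convex set $A$ and put $f=\operatorname{dist}(\cdot,A)$. Let $A^{-h}$ be the set of points whose closed $h$-neighborhood lies in $A$. By (A.1),
$$\mathbf P(t<f(\xi)\le t+h)\le C\alpha h+2\Delta\qquad(t,h\ge0).\tag{A.2}$$
Let $\theta=\nabla f(\xi)$ if $\xi\notin A$, and let $\theta$ be a fixed unit vector otherwise. Then $\zeta=-\theta^\top Z$ is standard normal and independent of $\xi$.

*Lower bound for $\mu(A)$.* Suppose that $\xi\notin A$ and $Y\in A^{-8}$. Then $Y+8\theta\in A$, while $\theta^\top x\le\theta^\top\xi-f(\xi)$ for all $x\in A$. Hence $\zeta\ge8+f(\xi)$. By (A.2), this event has probability at most $C\alpha+\Delta/4$. Therefore
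$$\mu(A)\ge\mathbf P(Y\in A^{-8})-C\alpha-\Delta/4\ge\nu(A)-\delta-C\alpha-\Delta/4.$$

*Upper bound for $\mu(A)$.* For $\lambda\ge1$, let $\mathcal E_\lambda=\{\lambda<f(Y)\le2\lambda\}$. Differentiating $\lambda^{-1}\int_\lambda^{2\lambda}\mathbf P(f(\xi+hZ)>t)\,dt$ at $h=1$ gives
$$\lambda^{-1}\mathbf E[Z^\top\nabla f(Y);\mathcal E_\lambda]\le2\omega,$$
because the sets $\{f\le t\}$ are convex.

By convexity, $Z^\top\nabla f(Y)\ge f(Y)-f(\xi)$. On $\mathcal E_\lambda\cap\{\xi\in A\}$ this difference exceeds $\lambda$. On $\mathcal E_\lambda\cap\{\xi\notin A\}$ it is at least $-\zeta$, and it can be negative only if $\lambda<f(\xi)\le2\lambda+\zeta$. Thus (A.2) gives
$$\mathbf P(\mathcal E_\lambda,\ \xi\in A)\le2\omega+\lambda^{-1}\mathbf E\bigl[\zeta_+\{C\alpha(\lambda+\zeta_+)+2\Delta\}\bigr]\le2\omega+C\alpha+\Delta/\lambda.$$
Summing over $\lambda=8,16,32,\dots$, we get
$$\mathbf P(8<f(Y)\le8p,\ \xi\in A)\le C(\omega+\alpha)\log(2p)+\Delta/4.$$

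If $\xi\in A$ and $f(Y)>8p$, then $\|Z\|>8p$ and $\xi\in A\setminus A^{-\|Z\|}$. Conditioning on $Z$ shows that this has probability at most
$$\mathbf E[(C\alpha\|Z\|+2\Delta);\ \|Z\|>8p]\le C\alpha+\Delta/4.$$
Finally, $\mathbf P(f(Y)\le8)\le\nu(A)+\delta+C\alpha$. Altogether,
$$|\mu(A)-\nu(A)|\le\delta+C(\omega+\alpha)\log(2p)+\Delta/2,$$
and the lemma follows. $\square$

**Lemma A.3.** *Let $\mu$ be $\sigma$-sub-Gaussian, and let $\nu$ be the centered normal law with the same covariance. For all $t>0$,*
$$\|(\mu-\nu)*\gamma_t\|_1\le C\bigl(\sigma^3\sqrt p\,t^{-3/2}+\sigma^4p\,t^{-2}\bigr).$$

*Proof.* Let $\sigma=1$. We may assume $t\ge4\sqrt p$, since otherwise the bound is trivial. Let $X\sim\mu$ and $G\sim\nu$; both are $1$-sub-Gaussian. The Cauchy–Schwarz inequality in $L^2(\gamma_t)$ gives
$$\|(\mu-\nu)*\gamma_t\|_1^2\le\iint e^{x^\top y/t}(\mu-\nu)(dx)(\mu-\nu)(dy)=\sum_{j\ge3}\frac{\|\mathbf EX^{\otimes j}-\mathbf EG^{\otimes j}\|_F^2}{j!\,t^j}.$$
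The term $j=3$ is at most $Cp/t^3$ by Lemma 3.3. For an independent copy $X'$ we have $\|\mathbf EX^{\otimes j}\|_F^2=\mathbf E(X^\top X')^j$, and likewise for $G$. By (3.2), the remaining terms sum to at most $C\sum_{j\ge4}(2\sqrt p/t)^j\le Cp^2/t^4$. $\square$

We need one more observation. Let $f_1,\dots,f_j$ be the densities of independent vectors with scores $\rho_l$ and Fisher information matrices $J_l$. Let $K$ be a tensor of order $j$. Putting one derivative on each factor gives
$$\|\langle K,\nabla^j(f_1*\dots*f_j)\rangle\|_1\le\mathbf E|\langle K,\rho_1\otimes\dots\otimes\rho_j\rangle|\le\langle K,(J_1\otimes\dots\otimes J_j)K\rangle^{1/2}.\tag{A.3}$$
For $K=\mathbf EX^{\otimes j}$, the right-hand side equals $(\mathbf E\prod_lX^\top J_lX')^{1/2}$, where $X'$ is an independent copy of $X$. For $K=x^{\otimes j}$, it equals $\prod_l(x^\top J_lx)^{1/2}$.

### A.2. Proof of Theorem 2.1

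Fix $p$. Let $\Delta(n,\sigma)$ be the supremum of the error in the theorem over all arrays in which every $X_i$ is $\sigma$-sub-Gaussian. We shall find an absolute constant $a_0$ such that, for all $n\ge2$, $\sigma\ge1$ and $0<\eta\le1/2$,
$$\Delta(n,\sigma)\le(\sigma/\eta)^{a_0}\sqrt{p/n}+\eta\,\Delta(\lfloor n/2\rfloor,\sqrt2\sigma).\tag{A.4}$$

*Step 1: parameters.* Put $L=\lceil(\sigma/\eta)^{a_1}\rceil$ and $m=Lp$. The absolute constant $a_1$ is chosen large, and then a second absolute constant $a_2$ is chosen large. The constants $C_\sigma$ below do not depend on these choices.

If $n<20m$, then (A.4) is trivial for large $a_0$. If $p<L^{a_2}$, it follows from the inequality of Bentkus (2005), which bounds the error by
$$Cp^{1/4}n^{-3/2}\sum\nolimits_i\mathbf E\|X_i\|^3\le C\sigma^3p^{7/4}/\sqrt n.$$
We therefore assume $n\ge20m$ and $p\ge L^{a_2}$. Then $m\le p^2$, and each fixed positive power of $p$ used below absorbs the factors $C_\sigma$, $L$ and powers of $\log p$. Set
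$$s=p^{2/5},\qquad k=\lceil4\log p\rceil.$$

*Step 2: blocks.* The matrices $\Sigma_i=\operatorname{Var}X_i$ average to $I$ and satisfy $0\preceq\Sigma_i\preceq\sigma^2I$. We use the matrix Chernoff inequality for sampling without replacement (Tropp, 2011, Theorem 2.2). It shows that a sum of $\ell$ of these matrices, chosen at random, is at least $\ell I/2$ except with probability $pe^{-\ell/(8\sigma^2)}$.

Apply a random permutation and a union bound. This shows that the indices can be relabeled and divided into

- an initial block $\{1,\dots,n_0\}$ with $n_0\ge n/4$,
- a reserve block of size $\lfloor n/2\rfloor$,
- four long blocks of size $m$ and $k$ short blocks of size $\lfloor m/k\rfloor$,

so that every block, and every segment $\{1,\dots,i\}$ with $i\ge s$, has total covariance at least half its size times $I$.

Apply Lemma 3.2 to each long and each short block, with a common value $u_0=C_\sigma s\log p\ge s$. Let $\Theta_l$ be the matrix obtained for the $l$-th block. Let $f_l$ be the density of its sum convolved with $\gamma_{\Theta_l+u_0I}$, and let $J_l$ be the corresponding Fisher information matrix. Number the long blocks first. Then
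$$\|J_l\|_F\le C_\sigma\sqrt p/m\quad(l\le4),\qquad\|J_l\|_F\le C_\sigma k\sqrt p/m\quad(l>4).\tag{A.5}$$
Put $f=f_1*\dots*f_{k+4}$, $\Theta=\sum_l\Theta_l$ and $u=(k+5)u_0$. We have
$$\operatorname{rank}\Theta\le C_\sigma p^{1/5}\log p,\qquad\operatorname{tr}\Theta\le C_\sigma Lp^{4/5},\qquad u\le C_\sigma p^{2/5}\log^2p.$$
Both $(\operatorname{rank}\Theta)^{1/4}\sqrt{\operatorname{tr}\Theta}$ and $p^{1/4}\sqrt u\log(2p)$ are therefore at most $C_\sigma Lp^{9/20}\log^2p\le\sqrt p$.

*Step 3: removing the noise.* Let $\mu_i$ be the law of $X_i$, and let $\mu$ be the law of $\sum_iX_i$. Let $\mu_{\rm in}$ and $\mu_{\rm res}$ be the laws of the sums over the initial and reserve blocks. Denote the corresponding normal laws by $\nu_i$, $\nu=\gamma_n$, $\nu_{\rm in}$ and $\nu_{\rm res}$. By affine invariance,
$$\Delta':=\|\mu_{\rm res}-\nu_{\rm res}\|_{\mathscr C}\le\Delta(\lfloor n/2\rfloor,\sqrt2\sigma).$$
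Apply Lemma A.1, and then Lemma A.2 to $\mu*\gamma_\Theta$ and $\nu*\gamma_\Theta$. This gives
$$\|\mu-\nu\|_{\mathscr C}\le4\delta+C\omega\log p+C\sqrt{p/n},\tag{A.6}$$
where, by the heat equation,
$$\delta=\|(\mu-\nu)*\gamma_{\Theta+uI}\|_{\mathscr C},\qquad\omega=\tfrac u2\|\operatorname{tr}\nabla^2(\mu*\gamma_{\Theta+uI})\|_{\mathscr C}.$$

We have $\mu*\gamma_{\Theta+uI}=\mu_{\rm in}*\mu_{\rm res}*f*\gamma_{u_0}$. Split $\mu_{\rm res}$ as $(\mu_{\rm res}-\nu_{\rm res})+\nu_{\rm res}$, and use (A.3) with $K=I$ together with (A.5):
$$\omega\le u\|\operatorname{tr}\nabla^2(f_1*f_2)\|_1\Delta'+u\|\operatorname{tr}\nabla^2\nu_{\rm res}\|_1\le C_\sigma u\sqrt p\,(\Delta'/m+1/n).$$
Consequently,
$$\omega\log p\le\Delta'/L+p/n.\tag{A.7}$$

*Step 4: replacement.* Replace $\mu_1,\dots,\mu_{n_0}$ successively by $\nu_1,\dots,\nu_{n_0}$. The $i$-th difference contains the convolution factor
$$(\mu_i-\nu_i)*\mu_{\rm res}*f*\gamma_{i/2},$$
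because $u_0I+\sum_{j<i}\Sigma_j\succeq iI/2$. Split $\mu_{\rm res}$ as in Step 3. Then replace all the remaining summands, in the presence of the factor $\nu_{\rm in}$. Both $\nu_{\rm in}$ and $\nu_{\rm res}$ have covariance at least $nI/8$. Hence
$$\delta\le\sum_{i\le n}\|(\mu_i-\nu_i)*\gamma_{n/8}\|_1+\Delta'\sum_{i\le n_0}r_i,\qquad r_i:=\|(\mu_i-\nu_i)*f*\gamma_{i/2}\|_1.\tag{A.8}$$
By Lemma A.3, the first sum is at most $C_\sigma\sqrt{p/n}$, and $\sum_{i>m}r_i\le C_\sigma\sqrt{p/m}$.

Let $i\le m$ and $h=f*\gamma_{i/2}$. Let $X$ have law $\mu_i$ or $\nu_i$; in both cases it is $\sigma$-sub-Gaussian. Taylor's formula gives
$$\mathbf Eh(\cdot-X)=\sum_{j<k}\frac{(-1)^j}{j!}\langle\mathbf EX^{\otimes j},\nabla^jh\rangle+R_k,\qquad\|R_k\|_1\le\frac1{k!}\mathbf E\|\langle X^{\otimes k},\nabla^kh\rangle\|_1.$$
The terms with $j\le2$ agree for the two laws. We bound the $L^1$ norms of the other terms by (A.3).

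- For $j=3$, use the three factors $f_l*\gamma_{i/6}$, $l\le3$. The sum $W$ of their Fisher information matrices satisfies $\|W\|\le18/i$ and $\|W\|_F\le C_\sigma\sqrt p/m$. Replacing each of the three matrices by $W$ increases (A.3). Lemma 3.3 then gives the bound $C_\sigma\sqrt p/(m\sqrt i)$.
- For $j=4$, use the four long blocks. Hölder's inequality, (3.2) and (A.5) give the bound $C_\sigma p/m^2$.
- For $5\le j<k$, use $j$ short blocks. The same argument gives $(C_\sigma k\sqrt p/m)^{j/2}$. These bounds sum to at most $p/m^2$.
- For $R_k$, use all the short blocks, for which $\operatorname{tr}J_l\le C_\sigma kp/m$. By Hölder's inequality and (3.2),
$$\|R_k\|_1\le(C_\sigma k^2p/m)^{k/2}/k!\le(C_\sigma/L)^{k/2}\le e^{-k}\le m^{-2}.$$

Thus $r_i\le C_\sigma\{\sqrt p/(m\sqrt i)+p/m^2\}$ for $i\le m$, and so $\sum_ir_i\le C_\sigma L^{-1/2}$. Combining (A.6)–(A.8), we obtain
$$\|\mu-\nu\|_{\mathscr C}\le C_\sigma\sqrt{p/n}+C_\sigma L^{-1/2}\Delta'.$$
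For large $a_1$ the last coefficient is at most $\eta$. This proves (A.4).

*Step 5: induction.* Fix $\eta$ by $\eta\,2^{a_0/2}\sqrt3=1/2$. Since $\lfloor n/2\rfloor\ge n/3$, induction on $n$ in (A.4), simultaneously for all $\sigma\ge1$, gives
$$\Delta(n,\sigma)\le2(\sigma/\eta)^{a_0}\sqrt{p/n}.$$
The case $n=1$ is trivial.

*Step 6: unequal parameters.* Let $X_i$ be $\sigma_i$-sub-Gaussian. Suppose only that, for some $\sigma_0\ge1$,
$$\sum\nolimits_i\operatorname{Var}X_i\succeq nI/2,\qquad\sum\nolimits_i\sigma_i^2\mathbf 1\{\sigma_i>\sigma_0\}\le n/4.\tag{A.9}$$
The summands with $\sigma_i\le\sigma_0$ then have total covariance at least $nI/4$. Pad them with zeros to obtain $n$ summands, standardize, and apply Step 5. Afterwards replace the other summands by means of Lemma A.3. If $\nu$ is the normal law with the same covariance as $\mu$, we obtain
$$\|\mu-\nu\|_{\mathscr C}\le C\sigma_0^{a_0}\sqrt{p/n}+C\sum\nolimits_i\bigl(\sigma_i^3\sqrt p\,n^{-3/2}+\sigma_i^4p\,n^{-2}\bigr).\tag{A.10}$$
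Under the hypotheses of the theorem, $\sigma\ge1$ and (A.9) holds with $\sigma_0=2\sigma^2$. We may assume $p\le n$, and the theorem follows. $\square$

### A.3. Proofs of the lower bounds

*Proof of Lemma 2.1.* For $p=1$, a Rademacher sum has an atom of mass at least $c/\sqrt n$.

Let $r=p-1\ge1$. Take $X=(\theta,\sqrt{1+\theta}\,G)$, where $\theta$ is Rademacher and $G\sim\mathcal N(0,I_r)$ is independent of $\theta$. This vector is $\sqrt2$-sub-Gaussian and has covariance $I_p$. The sum $S_n$ has the law of $(\xi,(1+\xi/\sqrt n)^{1/2}G)$, where $\xi$ is a normalized Rademacher sum independent of $G$.

Put $H=\{x_1\ge1/2\}$, $A=H\cap\{x_2^2+\dots+x_p^2\le r\}$ and $\pi_r=\mathbf P(\chi_r^2\le r)$. Then
$$\mathbf P(Z\in A)=\pi_r\mathbf P(Z\in H),\qquad\mathbf P(S_n\in A)\le(\pi_r-b)\mathbf P(S_n\in H),$$
where $b=\mathbf P(r-r/(3\sqrt n)<\chi_r^2\le r)$. The density of $\chi_r^2$ is at least $c/\sqrt r$ on $[r-\sqrt r/2,r]$, so $b\ge c\min\{1,\sqrt{p/n}\}$. The Paley–Zygmund inequality gives $\mathbf P(S_n\in H)\ge3/32$. The approximation errors on $A$ and $H$ therefore add up to at least $3b/32$. $\square$

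*Proof of Lemma 2.2.* The coordinates of $X$ are orthonormal. Each $v^\top X$ is a centered Gaussian quadratic form of variance one, which gives the exponential moment bound. For the last claim we use a convex version of the triangle statistic of Bubeck, Ding, Eldan and Rácz (2016).

Let $M(x)$ be the symmetric $q\times q$ matrix with zero diagonal and entries $x_{jk}/\sqrt q$. The function $F(x)=\operatorname{tr}(I+M(x))^4$ is convex. The traces of $M$ and $M^2$ have the same means at $S_n$ and at $Z$. The mean of $\operatorname{tr}M^3$ is $q(q-1)(q-2)q^{-3/2}n^{-1/2}$ at $S_n$ and zero at $Z$.

Each monomial in $q^2\operatorname{tr}M^4$ has mean $1/n$, $1+2/n$ or $3+6/n$ at $S_n$. The corresponding means at $Z$ are $0$, $1$ and $3$. Hence
$$\mathbf EF(S_n)-\mathbf EF(Z)\ge c\sqrt{q^3/n}\to\infty.$$

The matrix $M(S_n)$ is the off-diagonal part of $(nq)^{-1/2}G^\top G$, where $G$ is an $n\times q$ standard Gaussian matrix. The squared gradient of $F(S_n)$ with respect to $G$ is at most $Cn^{-1}\|G\|^2\|I+M(S_n)\|^6$. Similarly, $\|\nabla F(Z)\|^2\le C\|I+M(Z)\|^6$. For $q\le n$, both have bounded means by standard Gaussian matrix estimates (Vershynin, 2018, Chapter 4). The Gaussian Poincaré inequality shows that both variances are $O(1)$. By Chebyshev's inequality, a sublevel set of $F$ separates the two laws. $\square$

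## Appendix B. Proofs for Section 4

By affine invariance let $\Sigma=I$, and write $\Sigma_i=\operatorname{Var}X_i$. We may assume $p\le n$.

*Proof of Theorem 4.1 and of the first part of Theorem 4.2.* In both cases $S_n^*=n^{-1/2}\sum_iw_iX_i$. Here $w_i=\varepsilon_i$ for the weighted bootstrap. For Efron's bootstrap $w_i=N_i-1$, where $(N_i)$ is multinomial, and $\mathbf Ew_i^4\le4=:\kappa$.

Let $(w_i')$ be an independent copy of the weights, and let $S_n^{**}$ be the corresponding sum. Given both sets of weights, the vectors $(w_iX_i,w_i'X_i)\in\mathbb R^{2p}$ are independent. They are $\sigma_i$-sub-Gaussian with $\sigma_i^2=\sigma^2(w_i^2+w_i'^2)$, and their average covariance is
$$\Omega=\frac1n\sum_i\begin{pmatrix}w_i^2&w_iw_i'\\w_iw_i'&w_i'^2\end{pmatrix}\otimes\Sigma_i.$$
Note that $\mathbf E\sigma_i^4\le4\kappa\sigma^4$ and $\|\Sigma_i\|_F^2\le\sigma^4p$. With $\sigma_0^2=32\kappa\sigma^4$, we have
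$$\mathbf E\|\Omega-I_{2p}\|_F^2\le\frac{C\kappa\sigma^4p}n,\qquad\mathbf P\Bigl(\sum\nolimits_i\sigma_i^2\mathbf 1\{\sigma_i>\sigma_0\}>n/4\Bigr)\le\frac{C\kappa\sigma^4}n.\tag{B.1}$$

For i.i.d. weights, the first bound is a variance computation. The second is Chebyshev's inequality, since each term has mean at most $1/8$.

For multinomial weights, let $(x)_k$ denote the falling factorial. For $i\ne j$ we have $\mathbf E(N_i)_k(N_j)_l=(n)_{k+l}n^{-k-l}$. So mixed moments of bounded order differ by $O(1/n)$ from those of independent Poisson variables with mean one. This gives the first bound in (B.1), and also $\operatorname{Var}(n^{-1}\sum_i\sigma_i^4)\le C\sigma^8/n$. Hence $n^{-1}\sum_i\sigma_i^4\le\sigma_0^2/4$ except with probability $C/n$, which gives the second bound.

Thus, except with probability $C\kappa\sigma^4p/n$, the weights satisfy (A.9) and $\|\Omega-I\|_F\le1/2$. For such weights, apply (A.10) in dimension $2p$, together with Pinsker's bound $\|\gamma_\Omega-\gamma_I\|_1\le C\|\Omega-I\|_F$. Now average over the weights. The unconditional law of $(S_n^*,S_n^{**})$ is then within $\delta_0=C_{\sigma,\kappa}\sqrt{p/n}$ of $\mathcal N(0,I_{2p})$ on convex sets.

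The two sums are independent given the data. Using the sets $A\times A$ and $A\times\mathbb R^p$, we obtain
$$|\mathbf E\,\mathbf P^*(S_n^*\in A)-\gamma_1(A)|\le\delta_0,\qquad\mathbf E|\mathbf P^*(S_n^*\in A)-\gamma_1(A)|^2\le3\delta_0.\tag{B.2}$$
Theorem 2.1 completes the proof. $\square$

*Proof of the second part of Theorem 4.2.* For normal weights, $\mathbf P^*(S_n^*\in A)=\gamma_{\hat\Sigma}(A)$ with $\hat\Sigma=n^{-1}\sum_iX_iX_i^\top$. By (B.2) and Theorem 2.1, it suffices to show that $\operatorname{Var}\gamma_{\hat\Sigma}(A)\le C_\sigma p/n$. We may assume $n\ge C_\sigma p$. With $\hat\Sigma_{-i}=\hat\Sigma-X_iX_i^\top/n$, the Efron–Stein inequality gives
$$\operatorname{Var}\gamma_{\hat\Sigma}(A)\le\sum\nolimits_i\mathbf E\{\gamma_{\hat\Sigma}(A)-\gamma_{\hat\Sigma_{-i}}(A)\}^2.$$
By Bernstein's inequality on a net of the sphere, and by (3.1), we have $\hat\Sigma_{-i}\succeq I/2$ and $\|X_i\|^2\le n/4$ except with probability $Ce^{-n/C_\sigma}$. The exceptional events contribute at most $C_\sigma/n$ to the sum.

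Condition on $\hat\Sigma_{-i}\succeq I/2$, and put
$$\xi=(n\hat\Sigma_{-i})^{-1/2}X_i\mathbf 1\{\|X_i\|^2\le n/4\},\qquad\ell_\xi=d\gamma_{I+\xi\xi^\top}/d\gamma_1-1.$$
Outside the exceptional event, the $i$-th difference equals $\langle\mathbf 1_{A'},\ell_\xi\rangle$, where $A'=\hat\Sigma_{-i}^{-1/2}A$ and the inner product is that of $L^2(\gamma_1)$. Let $\xi'$ be an independent copy of $\xi$. Since $|\xi^\top\xi'|\le1/2$,
$$0\le\langle\ell_\xi,\ell_{\xi'}\rangle=\{1-(\xi^\top\xi')^2\}^{-1/2}-1\le(\xi^\top\xi')^2.$$
Bounding the operator norm of $\mathbf E\,\ell_\xi\otimes\ell_\xi$ by its Hilbert–Schmidt norm and using (3.2), we get
$$\mathbf E\langle\mathbf 1_{A'},\ell_\xi\rangle^2\le\{\mathbf E(\xi^\top\xi')^4\}^{1/2}\le C_\sigma p/n^2.$$
Summation over $i$ finishes the proof. $\square$

*Proof of Corollary 4.1.* Let $\delta$ be the bound for $\Delta^*$ plus the bound of Theorem 2.1. We may assume $\delta<1$. Let $F$, $F_n$ and $F^*$ be the distribution functions of $\psi(Z)$, of $\psi(S_n)$, and of $\psi(S_n^*)$ given the data. The sets $\{\psi\le t\}$ and $\{\psi<t\}$ are convex. Hence
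$$|F_n(t)-F(t)|\le\delta,\qquad\mathbf E|F^*(t)-F(t)|^2\le\delta^2,$$
and the same bounds hold for left limits.

Let $t_j$, $1\le j<N$, be the $j/N$-quantiles of $F$. By monotonicity, $\sup_t|F^*(t)-F(t)|$ is at most $1/N$ plus the largest discrepancy at the points $t_j$ and $t_j-$. Its mean is thus at most $1/N+\sqrt{2N}\,\delta$. Taking $N=\lceil\delta^{-2/3}\rceil$ gives
$$\mathbf E\sup\nolimits_t|F^*(t)-F_n(t)|\le C\delta^{2/3}.$$

Now let $F$ be continuous, put $x=\delta^{2/3}$, and choose $t_\pm$ with $F(t_\pm)=1-\alpha\pm x$. By Chebyshev's inequality, each of the events $\{\hat q(\alpha)<t_-\}$ and $\{\hat q(\alpha)>t_+\}$ has probability at most $\delta^2/x^2=x$. Therefore
$$|\mathbf P(\psi(S_n)>\hat q(\alpha))-\alpha|\le2x+\delta\le3\delta^{2/3}.$$
If $1-\alpha\pm x\notin(0,1)$, the corresponding one-sided bound is trivial. Substituting the value of $\delta$ proves all the claims. $\square$
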